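# LITTLEWOOD'S ONE-SPHERE PROBLEM AND HARMONIC FUNCTIONS IN THE UNIT BALL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimension $d\ge4$ a bounded continuous function on the unit ball is harmonic as soon as it has the mean value property on one sphere about each point. Nothing is assumed about the way the radius depends on the point. This answers Littlewood's one-circle question in these dimensions; in the disk the answer is known to be negative. We also obtain a variable-radius form of Furstenberg's theorem in hyperbolic space, and a one-sphere Liouville theorem. The case $d=3$ is not settled.

## 1. Introduction

A harmonic function equals its mean over every sphere bounding a ball in its domain. How few of these identities force a function to be harmonic?

For bounded functions on the hyperbolic plane one radius suffices, provided it is the same at every point. This is a case of Furstenberg's theorem [3]. Ben Natan, Benyamini, Hedenmalm, and Weit [2] deduced that theorem, and an extension to complex radial measures, from their Tauberian theorem for $L^1(G//K)$. A fixed radius makes the mean value property a convolution equation, to which the spherical transform applies.

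When the radius may depend on the point, no such transform is available. Kellogg [10] showed that one sphere about each point is enough for functions continuous up to the boundary. Littlewood [11] asked whether, in the disk, boundedness can replace continuity at the boundary.

For means over solid balls the answer is yes. After work of Baxter [1], Heath [9], and Veech [15] under additional conditions on the radius, this was proved in full by Hansen and Nadirashvili [6]. For circles the same authors found a counterexample [7]. To our knowledge, the question for spheres has remained open in every dimension $d\ge3$; see [5], [13].

We show that *for $d\ge4$ one sphere about each point is enough.*

The proof studies the walk that jumps from a point to a uniform point of its sphere. A non-harmonic solution would give two such walks that approach the same part of the boundary while living in disjoint sets. We show that their spheres must cross often, and that the spheres are spread out enough for crossing to force overlap.

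The use of a random walk goes back to [1], [9], [15], and its transfinite continuation is the "transfinite sweeping" of Hansen and Nadirashvili. Bounding a superposition of spheres in $L^2$ by an energy of the centers is an idea from the study of sphere packing; see Mitsis [12] and Oberlin [14]. The new ingredients are a form of that bound valid at all scales simultaneously (Lemma 6) and a crossing inequality (Lemma 7).

## 2. The main result

Let $\sigma_{x,t}$ be the normalized surface measure on the sphere with center $x$ and radius $t$.

**Theorem 1.** *Let $d\ge4$, and let $u$ be a bounded continuous function on the open unit ball of $\mathbb R^d$. Suppose that for every $x$ in the ball there is a radius $0<r(x)<1-|x|$ such that*

$$u(x)=\int u\,d\sigma_{x,r(x)}. \tag{2.1}$$

*Then $u$ is harmonic.*

The function $r$ need not be measurable, or locally bounded away from zero. By [7], the statement is false for $d=2$.

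## 3. Applications

The estimates behind Theorem 1 also hold in real hyperbolic space $\mathbb H^d$. There spheres and harmonic functions are those of the hyperbolic metric.

**Theorem 2.** *Let $d\ge4$ and $R_0<\infty$. If a bounded continuous function $u$ on $\mathbb H^d$ satisfies (2.1) at every $x$ for some $0<r(x)\le R_0$, then $u$ is harmonic.*

Consequently, in these dimensions the radial measure in Furstenberg's theorem may change arbitrarily from point to point, as long as its support stays bounded.

**Corollary 3.** *Let $d\ge4$, and let $u$ be bounded and continuous on $\mathbb H^d$. Suppose that for every $x$ there is a probability measure $m_x$, radial about $x$, with no atom at $x$ and supported within distance $R_0$ of $x$, such that $u(x)=\int u\,dm_x$. Then $u$ is harmonic.*

Our last application is a Liouville theorem. Its analogue for solid balls is due to Hansen and Nadirashvili [8], and its analogue for circles in the plane to Hansen [4].

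**Theorem 4.** *Let $d\ge4$ and $R_0<\infty$. If a bounded continuous function $u$ on $\mathbb R^d$ satisfies (2.1) at every $x$ for some $0<r(x)\le |x|+R_0$, then $u$ is constant.*

## 4. Proofs

*Proof of Theorems 1, 2, and 4.* We refer to the three theorems as cases (B), (H), and (E). Let $X=\mathbb H^d$ in case (H), and $X=\mathbb R^d$ otherwise. Let $U$ be the unit ball in case (B), and $U=X$ otherwise. We write $|x-y|$ for distance, and $|x|$ for distance from the origin.

Put $\operatorname{sn}t=\sinh t$ in case (H), and $\operatorname{sn}t=t$ otherwise. Constants may depend on $d$, and in case (H) on $R_0$. Thus $\operatorname{sn}t\asymp t$ for all lengths comparable to or smaller than the radii.

With $\omega$ the area of the unit sphere, the fundamental solution and the Green function of a ball with pole at its center are

$$N(y,z)=\frac1\omega\int_{|y-z|}^\infty\frac{dt}{\operatorname{sn}^{d-1}t},\qquad G_{y,a}(z)=\frac1\omega\int_{\min(|y-z|,a)}^{a}\frac{dt}{\operatorname{sn}^{d-1}t}.$$

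They satisfy

$$N(y,z)-\int N(x,z)\,d\sigma_{y,a}(x)=G_{y,a}(z),\qquad \int G_{y,a}\asymp a^2. \tag{4.1}$$

We may assume that $u$ is real. We may also assume that $r$ is Borel. Indeed, take the least $k$ for which (2.1) holds at $x$ with an allowed radius that is at least $1/k$, and in case (B) at most $1-|x|-1/k$. Let $r(x)$ be the largest such radius. By continuity of $u$, this choice is Borel.

Let $D_y$ be the closed ball with center $y$ and radius $r(y)$. Put $\sigma_y=\sigma_{y,r(y)}$ and $G_y=G_{y,r(y)}$. When two centers $y,y'$ occur, we write $r=r(y)$, $r'=r(y')$, and $\delta=|y-y'|$.

There are seven steps.

(1) Embed the walk on spheres in Brownian motion.

(2) Compute how two spheres meet.

(3) Show that the weighted landing measure of the walk lies in $L^2$ and is close to a bounded function.

(4) Show that the time spent inside a ball in small jumps is controlled by the spheres crossing its boundary.

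(5) Combine (3) and (4) into an inequality for two walks.

(6) Deduce that walks confined to disjoint sets have mutually singular exit laws.

(7) Represent $u$ as a Poisson integral.

### Step (1). The walk

Let $\beta$ be Brownian motion on $X$ with generator $\Delta$. Let $\zeta$ be its exit time from $U$, which is infinite in cases (H) and (E).

Put $T_0=0$. If $T_\alpha<\zeta$, let $T_{\alpha+1}$ be the first later time at which $\beta$ meets $\partial D_{\beta(T_\alpha)}$. Otherwise let $T_{\alpha+1}=\zeta$. At limit ordinals take suprema.

The numbers $\mathbb E e^{-T_\alpha}$ decrease strictly as long as $\mathbb P(T_\alpha<\zeta)>0$. Hence $T_\alpha=\zeta$ almost surely for some countable ordinal $\alpha$, and the intervals $[T_\alpha,T_{\alpha+1})$ partition $[0,\zeta)$. We call the times $T_\alpha<\zeta$ *stations*, and say that a station lies in a set if $\beta(T_\alpha)$ does.

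Let $S'\le S$ be stopping times whose values are stations or $\zeta$. The part of the walk between them is a *run*. Its *initial measure* $\pi$ is the law of $\beta(S')$ on $\{S'<S\}$. Its *jump measure* is

$$\mu(E)=\mathbb E\,\#\{\alpha:\ S'\le T_\alpha<S,\ \beta(T_\alpha)\in E\}.$$

To any measure $\mu$ on $U$ we attach the *time density* and the *weighted landing measure*

$$\tau=\int G_y\,d\mu(y),\qquad \nu=\int r(y)^2\,\sigma_y\,d\mu(y).$$

We write $\tau^F,\nu^F$ when $\mu$ is restricted to a Borel set $F$. The function $\tau$ is lower semicontinuous, so a constant that bounds it almost everywhere bounds it everywhere. If $\tau$ is bounded, $\mu$ has no atoms. By (4.1), $\|\tau\|_1\asymp\int r^2d\mu$.

For a run, the strong Markov property shows that $\tau$ is the density of the expected occupation measure of $\beta$ during $[S',S)$.

Moreover, let $f\ge0$ be a continuous superharmonic function on $X$ that vanishes at infinity. Then

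$$\int\Big(f(y)-\int f\,d\sigma_y\Big)d\mu(y)=\mathbb E\big[f(\beta(S'))-f(\beta(S));\ S'<S\big], \tag{4.2}$$

where $f(\beta(\infty))=0$. To see this, truncate the run at $T_\alpha$ and use transfinite induction. The successor step is the strong Markov property. At a limit ordinal, use monotone convergence on the left, and continuity of paths with dominated convergence on the right.

### Step (2). Two spheres

For $a,b,\delta>0$ put

$$q=\frac{\delta^2+b^2-a^2}{2\delta b}\ \text{ in }\mathbb R^d,\qquad q=\frac{\cosh\delta\cosh b-\cosh a}{\sinh\delta\sinh b}\ \text{ in }\mathbb H^d.$$

If a triangle with sides $a,b,\delta$ exists, $q$ is the cosine of the angle opposite $a$. Define

$$K(\delta;a,b)=c_d\,\frac{(1-q^2)_+^{(d-3)/2}}{\operatorname{sn}^{d-2}a\ \operatorname{sn}b\ \operatorname{sn}\delta}.$$

For a suitable constant $c_d>0$, and $|y-y'|=\delta$, we have

$$\int f(|z-y'|)\,d\sigma_{y,a}(z)=\omega\int_0^\infty f(b)\,K(\delta;a,b)\operatorname{sn}^{d-1}b\;db. \tag{4.3}$$

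Indeed, use polar coordinates about $y'$. The cosine $q$ of the angle with the direction of $y$ has density proportional to $(1-q^2)^{(d-3)/2}$, and $|\partial a/\partial q|=\operatorname{sn}\delta\operatorname{sn}b/\operatorname{sn}a$.

Thus $K(|y-y'|;a,b)$ is the kernel of the composition of the spherical means of radii $a$ and $b$. It is symmetric in $a,b$, and it vanishes unless $|\delta-a|\le b$.

**Lemma 5.** (a) *If $b\le a$ and $\delta>0$, then*
$$\int G_{y',b}\,d\sigma_{y,a}\le Cb^2K(\delta;a,b).$$

(b) *Let $r'\le r$, $a\in[r/2,r]$, and $s,t\in[1/2,1]$. Put*
$$H_a=\frac{(1+r'/\delta)^{1/2}}{r^{d-2}r'\delta}\,\mathbf 1_{\{|\delta-a|\le r'\}}.$$
*Then*
$$K(\delta;a,sr')\le CH_a,\qquad |K(\delta;a,sr')-K(\delta;a,tr')|\le C|s-t|^{1/2}H_a .$$

*Proof.* Regard $q$ as a function of $b$. Then

$$q'(b)=\frac{\operatorname{sn}'\delta}{\operatorname{sn}\delta}-q(b)\,\frac{\operatorname{sn}'b}{\operatorname{sn}b}. \tag{4.4}$$

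(a) By (4.4), $q>0$ wherever $q'\le0$. Also, $q'(b)$ has the sign of $a^2+b^2-\delta^2$, respectively of $\cosh a\cosh b-\cosh\delta$, and both increase with $b$. Therefore, if $q'(b)\le0$ or $q(b)\le0$, then $|q(t)|\ge|q(b)|$ for all $t\le b$.

In the remaining case $0<q(b)\le q(a)$ and $q'(a)>0$. In $\mathbb R^d$ this gives $q(a)^2=\delta^2/4a^2<1/2$. In $\mathbb H^d$ it gives

$$q(a)^2=\tanh^2(\delta/2)\coth^2a<\frac{\cosh^2a}{1+\cosh^2a}.$$

In all cases $(1-q(t)^2)_+\le C(1-q(b)^2)_+$ for $t\le b$. Hence $tK(\delta;a,t)\le CbK(\delta;a,b)$. Now apply (4.3), using $G_{y',b}(z)\le C|z-y'|^{2-d}$.

(b) The first bound is immediate. For the second, (4.4) gives $|q'(b)|\le C(1/\delta+1/r')$ wherever $|q|\le1$ and $b\in[r'/2,r']$. Since $d\ge4$, the function $(1-q^2)_+^{(d-3)/2}$ is Hölder continuous with exponent $1/2$. Finally, the factor $1/\operatorname{sn}b$ changes by at most $C|s-t|/r'$. ∎

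### Step (3). The landing measure

**Lemma 6.** *Let $\mu$ be a measure on $U$ with $\tau\le\Theta$ and $\|\tau\|_1\le V<\infty$. Then $\nu$ has a density in $L^2$, and*

$$\|\nu\|_2^2=\iint r^2r'^2K(\delta;r,r')\,d\mu(y)\,d\mu(y')\le C\Theta V. \tag{4.5}$$

*For every $0<\kappa\le1/4$ there is a function $\nu^\flat$ with*

$$0\le\nu^\flat\le C\kappa^{-2}\Theta,\qquad \|\nu-\nu^\flat\|_2^2\le C\kappa^{1/2}\Theta V. \tag{4.6}$$

*Proof.* For $s\in[1/2,1]$ put $\nu_s=\int r^2\sigma_{y,sr}\,d\mu(y)$.

Suppose first that $1/n\le r\le n$ almost everywhere for $\mu$. Then $\mu$ is finite. The function $1/\delta$ is $\mu\times\mu$-integrable, because $\tau$ is bounded. The kernels $K(\delta;sr,tr')$ are continuous for $\delta>0$ and bounded by $C_n/\delta$.

Convolve the measures $\nu_s$ with a radial approximate identity. The mollified kernels are again bounded by $C_n/\delta$, so dominated convergence gives $\nu_s\in L^2$ and

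$$\int\nu_s\nu_t=\iint r^2r'^2K(\delta;sr,tr')\,d\mu\,d\mu .$$

By symmetry and Lemma 5(b),

$$\|\nu_s\|_2^2\le CI_s,\qquad \|\nu_s-\nu_t\|_2^2\le C|s-t|^{1/2}(I_s+I_t), \tag{4.7}$$

where

$$I_s=\iint_{r'\le r}r^2r'^2H_{sr}\,d\mu\,d\mu .$$

We split $I_s$ into two parts.

Suppose $\delta\le r'/4$ and $H_{sr}\ne0$. Then $r\le3r'$, and

$$r'^2H_{sr}\le Cr'^{\,2-d}(r'/\delta)^{3/2}\le C\delta^{2-d}\le CG_{y'}(y).$$

These pairs contribute at most $C\int r^2\tau(y)\,d\mu(y)\le C\Theta V$.

Suppose $\delta>r'/4$ and $H_{sr}\neq0$. Then $r\le10\delta$, and the sphere with center $y$ and radius $sr$ passes within distance $r'$ of $y'$. Hence

$$H_{sr}\le\frac{C}{r^{d-1}r'}\le Cr'^{\,-d}\,\sigma_{y,sr}\big(B(y',2r')\big).$$

Let $M$ be the uncentered Hardy–Littlewood maximal operator, taken over balls of radius at most $2R_0$ in case (H). It is bounded on $L^2$. These pairs contribute at most

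$$C\int r'^2\inf_{D_{y'}}M\nu_s\;d\mu(y')\le C\int\tau\,M\nu_s\le C(\Theta V)^{1/2}\|\nu_s\|_2 .$$

Thus $I_s\le C\Theta V+C(\Theta V)^{1/2}I_s^{1/2}$. Since $\|\nu_s\|_2$ is finite, so is $I_s$, and therefore $I_s\le C\Theta V$.

The constants do not depend on $n$. By monotone convergence, (4.5) and the bound $\|\nu_s-\nu_t\|_2^2\le C|s-t|^{1/2}\Theta V$ hold for general $\mu$.

Finally, put $\nu^\flat=\kappa^{-1}\int_{1-2\kappa}^{1-\kappa}\nu_s\,ds$. The second inequality in (4.6) follows at once. The contribution of a center $y$ to $\nu^\flat$ has density at most $C\kappa^{-1}r^{2-d}$, on a shell where $G_y\ge c\kappa r^{2-d}$. Hence $\nu^\flat\le C\kappa^{-2}\tau$. ∎

### Step (4). The crossing inequality

For a run with initial measure $\pi$ and jump measure $\mu$, and a Borel set $F\subset U$, put

$$\pi^F=\pi+\int_{U\setminus F}\sigma_{y'}\,d\mu(y').$$

This measure records the start of the run and the landings of jumps from outside $F$.

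**Lemma 7.** *Suppose that $\mu$ has no atoms in $F$. For every $y\in U$,*

$$\int_{\{y'\in F:\ r'\le r\}}\Big(\int G_yG_{y'}\Big)d\mu(y')\le Cr^2\int G_y\,d\pi^F+C\int_F r^2r'^2K(\delta;r,r')\,d\mu(y').$$

*Proof.* Let $\phi$ be a bounded function, radial about $y$, with $0\le\phi\le G_y$. Let $m(t)$ be its integral over $B(y,t)$, and put $m=m(r)\le Cr^2$.

The potentials $N\phi$ and $N\sigma_y$ are continuous, superharmonic, and vanish at infinity. The function $\psi=N\phi-mN\sigma_y$ vanishes outside $D_y$, and inside it equals

$$\psi(x)=\frac1\omega\int_{|x-y|}^{r}\frac{m(t)}{\operatorname{sn}^{d-1}t}\,dt .$$

Hence $0\le\psi\le mG_y$. Apply (4.2) to the two potentials and subtract. This gives the absolutely convergent inequality

$$\int\Big(\psi(y')-\int\psi\,d\sigma_{y'}\Big)d\mu(y')\le m\int G_y\,d\pi .$$

Let $F'=\{y'\in F: r'\le r\}$. On $F'$ we use (4.1) to write the integrand as

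$$\int\phi\,G_{y'}-m\int G_{y'}\,d\sigma_y .$$

Off $F'$ we bound it below by $-m\int G_y\,d\sigma_{y'}$. We obtain

$$\int\phi\,\tau^{F'}\le m\Big[\int G_y\,d\pi^F+\int_{F'}\!\int G_{y'}\,d\sigma_y\,d\mu(y')+\int_{F\setminus F'}\!\int G_y\,d\sigma_{y'}\,d\mu(y')\Big].$$

In each of the last two terms, the Green function of the smaller ball is integrated over the larger sphere. By Lemma 5(a), both inner integrals are at most $C\min(r,r')^2K(\delta;r,r')$. Now let $\phi$ increase to $G_y$. ∎

### Step (5). Two walks

**Lemma 8.** *Consider two runs, indexed by $i=1,2$. Let $F_0\subset F$ be Borel sets, and suppose that $\tau_i^F\le\Theta$ and $\|\tau_i^F\|_1\le V$. Let $A_1,A_2\subset U$ be disjoint Borel sets. Put*

$$\mathcal E=\sum_{i\ne j}\int_{F_0}r^2\Big(\int G_y\,d\pi_j^F\Big)d\mu_i(y),\qquad \ell=\sum_i\nu_i^F(U\setminus A_i).$$

*Then, for $0<\kappa\le1/4$,*

$$\int\tau_1^{F_0}\tau_2^{F_0}\le C\mathcal E+C\kappa^{1/4}\Theta V+C\kappa^{-2}\Theta\ell. \tag{4.8}$$

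*Proof.* Write the left side as a double integral over the two centers, and split it according to which radius is larger. Apply Lemma 7 to each part. By (4.5) and polarization, the result is

$$\int\tau_1^{F_0}\tau_2^{F_0}\le C\mathcal E+C\int\nu_1^F\nu_2^F .$$

Since $A_1\subset U\setminus A_2$, Lemma 6 gives

$$\int_{A_1}\nu_1^F\nu_2^F\le\|\nu_1^F-(\nu_1^F)^\flat\|_2\,\|\nu_2^F\|_2+\|(\nu_1^F)^\flat\|_\infty\,\nu_2^F(A_1)\le C\kappa^{1/4}\Theta V+C\kappa^{-2}\Theta\ell .$$

The integral over $U\setminus A_1$ is estimated in the same way, decomposing $\nu_2^F$ instead. ∎

### Step (6). Disjoint sets have singular exit laws

Let $\xi$ be the limit of $\beta(t)$ as $t\uparrow\zeta$. It lies on the boundary sphere in cases (B) and (H). In case (E) it is the single point at infinity.

**Proposition 9.** *Let $A_1,A_2\subset U$ be disjoint Borel sets. Start two walks from finite measures $\pi_1,\pi_2$ with compact support in $U$. Let $S_i$ be the first station of the $i$-th walk outside $A_i$, or $\zeta$ if there is none. Then the laws of $\xi$ on the events $\{S_1=\zeta\}$ and $\{S_2=\zeta\}$ are mutually singular.*

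*Proof.* Constants may now depend on the two walks. Consider the runs from $0$ to $S_i$. Let $\lambda_i$ be the law of $\beta(S_i)$ on $\{S_i<\zeta\}$. If $g$ is the Green function of $U$, then $\tau_i=g\pi_i-g\lambda_i$ almost everywhere.

Put $\gamma(z)=g(0,z)$. Fix $x$, and let $z$ tend to the boundary. The ratio $g(x,z)/\gamma(z)$ converges, uniformly in the direction of $z$, to the Poisson kernel $P(x,\cdot)$; in case (E), $P\equiv1$. The mean of this ratio over any sphere about the origin is at most $1$.

By dominated convergence, $(g\pi_i-g\lambda_i)/\gamma$ converges in $L^1$ of the sphere of directions to $p_i=P\pi_i-P\lambda_i$. This is the density of the law of $\xi$ on $\{S_i=\zeta\}$. In case (E) it is a constant, the mass of that event.

Suppose that $p_1p_2$ is not zero almost everywhere. Since $\pi_i$ has compact support, near the boundary we then have

$$\tau_i\le C\gamma,\qquad \int\tau_1\tau_2\,d\sigma_{0,t}\ge c\,\gamma(t)^2\quad\text{for almost every }t. \tag{4.9}$$

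In each case we shall choose sets $F_0\subset F$ depending on a limiting parameter, and a normalizing quantity $Z$. With $\bar r=\sup_Fr$, they will satisfy

$$\int\tau_1^{F_0}\tau_2^{F_0}-C\mathcal E\ge cZ,\qquad \Theta V=O(Z),\qquad \Theta\bar r^2=O(Z), \tag{4.10}$$

where $C$ is the constant in (4.8). The jumps counted will occur only after $\beta$ has left a compact set, and these compact sets will exhaust $U$.

This gives a contradiction, as follows. A jump landing outside $A_i$ ends the run, at a time $S_i<\zeta$. The probability that this happens after $\beta$ has left the compact set tends to zero. Hence $\ell=o(\bar r^2)$. In (4.8) we first choose $\kappa$ small and then pass to the limit, contradicting (4.10).

*Case* (H). Let $R\to\infty$. Let $\Lambda=\{R\le|z|\le R+1\}$, and let $\Lambda'$ be its closed $2R_0$-neighborhood. Let $F_0$ and $F$ consist of the centers whose balls meet $\Lambda$ and $\Lambda'$, respectively.

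For large $R$, the measures $\pi_j^F$ give no mass to $\Lambda'$. The functions $G_y$ with $y\in F_0$ vanish off $\Lambda'$, so $\mathcal E=0$. Put $Z=e^{-(d-1)R}$. By (4.9) we may take $\Theta=CZ$ and $V=C$, and

$$\int\tau_1^{F_0}\tau_2^{F_0}\ge\int_\Lambda\tau_1\tau_2\ge cZ .$$

This proves (4.10).

*Case* (B). Put $\Lambda(s)=\{z\in U:1-|z|\le s\}$. Near the boundary $\gamma(z)\asymp1-|z|$. The expected time spent by $\beta$ in $\Lambda(s)$ is at most $Cs^2$.

We first show that large balls contribute little to a thin layer. Put

$$e_i(s,s')=\int_{\{r>s'\}}\sigma_y(\Lambda(s))\,d\mu_i(y).$$

We claim that

$$\limsup_{s\to0}e_i(s,Ls)\le C/L\qquad(L\ge1). \tag{4.11}$$

The centers with $r>1/4$ have finite $\mu_i$-measure, so their contribution tends to zero by dominated convergence.

Suppose that $s<r\le1/4$ and that $D_y$ meets $\Lambda(s)$. Then $|y|\ge1/2$ and $D_y\subset\Lambda(3r)$. For $z\in\partial D_y$, let $\theta$ be the angle between $z-y$ and $y$. Then

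$$1-|z|\ge\tfrac12(1-|z|^2)\ge\tfrac r2(1-\cos\theta),$$

so $\sigma_y(\Lambda(s))\le Cs/r$. Those of these balls with $t<r\le2t$ lie in $\Lambda(6t)$, and each accounts for expected time at least $ct^2$. Their centers therefore have $\mu_i$-measure at most $C$. Summing over dyadic $t\ge Ls$ proves (4.11).

We also have

$$\int_{\Lambda(s)}G_y\le s^2\,\sigma_y(\Lambda(s))\qquad\text{if }r(y)>s. \tag{4.12}$$

Indeed, $G_y$ is a superposition of the measures $\sigma_{y,t}$, $0<t<r$, with weight at most $(r-t)\,dt$. Only radii $t>r-s$ reach $\Lambda(s)$. Moreover $\sigma_{y,t}(\Lambda(s))$ increases with $t$, because $U\setminus\Lambda(s)$ is convex and contains $y$.

Now fix $L\ge1$ and $L'\ge3L$, let $\varepsilon\to0$, and put $Z=\varepsilon^3$. Define

$$F_0=\{y: r\le L\varepsilon,\ D_y\cap\Lambda(\varepsilon)\ne\emptyset\},\qquad F=\{y: r\le L'\varepsilon,\ D_y\cap\Lambda(3L\varepsilon)\ne\emptyset\}.$$

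Their balls lie in $\Lambda(3L\varepsilon)$ and $\Lambda(3L'\varepsilon)$, respectively. We may take $\Theta=CL'\varepsilon$ and $V=C(L'\varepsilon)^2$.

By (4.9), (4.11), and (4.12), for small $\varepsilon$,

$$\int\tau_1^{F_0}\tau_2^{F_0}\ge\int_{\Lambda(\varepsilon)}\tau_1\tau_2-C\varepsilon^3\sum_ie_i(\varepsilon,L\varepsilon)\ge(c-C/L)Z .$$

Next, $\tau_i^{F_0}\le CL\varepsilon$ everywhere, and this function vanishes off $\Lambda(3L\varepsilon)$. For small $\varepsilon$ we have $\pi_j^F(\Lambda(3L\varepsilon))\le e_j(3L\varepsilon,L'\varepsilon)$. Hence, by (4.11),

$$\mathcal E\le C(L\varepsilon)^3\,L/L' .$$

Choosing first $L$ and then $L'$ large gives (4.10).

*Case* (E). Fix $L\ge4$ and $0<\eta\le1/36$, let $R\to\infty$, and put $Z=R^{4-d}$. We shorten each run as follows. It begins at the first station with $|\beta|\ge\eta R$. It ends at $S_i$ or at the first station with $|\beta|\ge LR$, whichever is earlier. It is empty if $S_i$ precedes its beginning. We apply Lemma 8 to the shortened runs, with

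$$F=\{|y|<LR\},\qquad F_0=F\cap\{|y|\ge R/3\}.$$

Let $R$ be so large that $R_0\le\eta R$ and the original initial measures are supported in $B(0,\eta R/2)$. The new initial measures then lie in $\{|x|\le3\eta R\}$. The new jump measures are carried by $F$, and all their balls lie in $B(0,3LR)$. So we may take $V=C(LR)^2$.

The shortened runs begin no earlier than the exit of $\beta$ from $B(0,\eta R)$. The exit law has bounded density relative to $\sigma_{0,\eta R}$. So we may take $\Theta=C(\eta R)^{2-d}$.

Balls with centers in $\{|y|<R/3\}$ miss the annulus $\{R\le|z|\le2R\}$. The expected time that $\beta$ spends in this annulus after reaching distance $LR$ is at most $CL^{2-d}R^2$. Thus (4.9) gives

$$\int\tau_1^{F_0}\tau_2^{F_0}\ge(c-CL^{2-d})Z .$$

If $|x|\le3\eta R$ and $y\in F_0$, then $|x-y|\ge R/4$ and $|x-y|\ge r(y)-4\eta R$. Hence $G_y(x)\le C\eta R^{2-d}$, and

$$\mathcal E\le C\eta R^{2-d}V\le C\eta L^2Z .$$

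Choosing first $L$ large and then $\eta$ small gives (4.10). ∎

### Step (7). The Poisson representation

Start $\beta$ at a point $x$. Exhaust $U$ by concentric open balls $U_n$, relatively compact in $U$. Let $R_n$ be the first station outside $U_n$. Then $R_n<\zeta$ and $R_n\uparrow\zeta$.

By (2.1), the continuity of $u$, and the transfinite induction used for (4.2), the family $u(\beta(T_\alpha\wedge R_n))$ is a bounded martingale in $\alpha$. Therefore

$$u(\beta(T_\alpha))=\mathbb E_x\big[u(\beta(R_n))\mid\mathcal F_{T_\alpha}\big]\quad\text{on }\{T_\alpha\le R_n\}.$$

In particular, $u(\beta(R_n))$ is a bounded martingale in $n$. Let $Y$ be its limit. Then $u(x)=\mathbb E_xY$, and

$$u(\beta(T_\alpha))=\mathbb E_x[Y\mid\mathcal F_{T_\alpha}]\quad\text{on }\{T_\alpha<\zeta\}.$$

The martingale $\mathbb E_x[Y\mid\mathcal F_t]$ has a continuous version, which tends to $Y$ as $t\uparrow\zeta$. Hence $u(\beta)$ tends to $Y$ along all the stations.

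Fix $a<b$, and put $A_1=\{u>b\}$ and $A_2=\{u<a\}$. On $\{Y>b\}$ there are $n$ and $k$ such that $\beta(R_n)\in U_k$ and every station from $R_n$ onward lies in $A_1$. Apply the strong Markov property at $R_n$. The law of $\xi$ on $\{Y>b\}$ is thus dominated by a countable sum of exit laws of the kind considered in Proposition 9.

The same holds for $\{Y<a\}$ and $A_2$, from any starting point $x'$. The exit laws from different points are equivalent. Proposition 9 therefore yields

$$\mathbb P_x(Y>b\mid\xi)\;\mathbb P_{x'}(Y<a\mid\xi)=0\quad\text{for almost every }\xi .$$

Take $x'=x$ and let $a,b$ run through the rationals. This shows that $Y=\varphi_x(\xi)$ almost surely, for a bounded measurable function $\varphi_x$. Taking arbitrary $x'$ shows that $\varphi_x=\varphi_{x'}$ almost everywhere.

So there is a single bounded function $\varphi$ with $u(x)=\mathbb E_x\varphi(\xi)$ for all $x$. In cases (B) and (H), $u$ is the Poisson integral of $\varphi$, and hence harmonic. In case (E), $\xi$ takes only one value, and $u$ is constant. □

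*Proof of Corollary 3.* We may assume that $u$ is real. The function $t\mapsto\int u\,d\sigma_{x,t}-u(x)$ is continuous on $(0,R_0]$. Its integral against the radial distribution of $m_x$ is zero, so it vanishes somewhere in that interval. Apply Theorem 2. □

*Remark.* The hypothesis $d\ge4$ is used for Lemma 5(b) and Lemma 6. When $d=3$, the kernel $K$ has a jump where the two spheres become tangent, and the argument does not give the approximation (4.6). We have no proof of Theorems 1, 2, or 4 in that dimension.
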